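# The random-coding exponent and list-decoding capacity in subexponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guessing Random Additive Noise Decoding (GRAND) attains the random-coding error exponent, but needs exponentially many guesses. We show that exponential work is unnecessary. On every finite-state channel, Gallager's exponent $E_r(R)$ is attained by codes with polynomial-time encoding and $2^{O(n/\log n)}$-time decoding. For the binary symmetric channel the codes can be made explicit on an interval of rates ending at capacity. In polynomial time we attain any exponent below $E_r(R)/2$, which near capacity is twice the Blokh–Zyablov exponent. We also give explicit binary codes that reach list-decoding capacity with subexponential list size and decoding time. The main tool is a soft-decision decoder for Reed–Solomon codes that works up to the information-theoretic limit.

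## 1. Introduction

### 1.1 The question and previous results

Duffy, Li and Médard [1] perform maximum-likelihood decoding by trying noise sequences in decreasing order of probability. Their decoder attains the random-coding exponent, even for noise with memory, and is much cheaper than exhaustive search at high rates. Its cost is still $2^{\Theta(n)}$ at block length $n$. The question behind their work is how much computation optimal reliability requires.

For a discrete memoryless channel, no code beats $E_r(R)$ at rates between the critical rate and the capacity $C$ [2, 3]. To my knowledge, the state of the art is as follows, already for the binary symmetric channel (BSC).

* **Optimal exponent.** All known schemes attaining $E_r(R)$ at these rates take time $2^{\Omega(n)}$. They include GRAND, trellis decoding and information-set decoding [4]. Thommesen [5] showed that random concatenated codes attain $E_r(R)$, but under maximum-likelihood decoding.
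* **Polynomial time.** The benchmark is the Blokh–Zyablov exponent [6], which improves on Forney's [7] and can be approached in linear time [8, 9]. It equals $\max_{R<r<C}(r-R)/\int_0^r dx/E(x)$, where $E$ is the exponent of the inner codes. On the BSC, $E(x)\sim c(C-x)^2$, so this is $(\frac14+o(1))E_r(R)$ as $R\to C$.
* **Worst-case errors.** Explicit binary codes can be list decoded up to the Blokh–Zyablov radius [10]. Random concatenated codes reach list-decoding capacity, with no fast decoder known [11]. Reaching capacity explicitly over a fixed alphabet is a major open problem [12]. I know of no earlier explicit binary family that does so even with list size $2^{o(n)}$.

### 1.2 Results

Rates are in nats, except in Theorem 3. A finite-state channel has finite input and output alphabets, $A$ states, and a kernel $W(y,\sigma'\mid x,\sigma)$. Let $W_b(y\mid x,\sigma)$ be its law on blocks of length $b$ from initial state $\sigma$. Define

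$$E_{0,b}(\rho)=\max_\mu\min_\sigma\;-\frac1b\ln\sum_y\Big(\sum_x\mu(x)W_b(y\mid x,\sigma)^{1/(1+\rho)}\Big)^{1+\rho},$$

where $\mu$ ranges over distributions on input blocks. Gallager [2, §5.9] shows that $E_{0,b}$ converges uniformly on $[0,1]$ to a limit $E_0$. The random-coding exponent is

$$E_r(R)=\max_{0\le\rho\le1}\big(E_0(\rho)-\rho R\big).$$

This covers all discrete memoryless channels. For additive Markov noise it is the exponent of GRAND in [1].

Below, a code comes with a description of polynomial size and a polynomial-time encoder. It is *explicit* if the description can be computed in deterministic polynomial time. Decoders are deterministic and their running times are worst-case. Error probabilities are averaged over messages, and the bounds hold from every initial state.

**Theorem 1.** Fix a finite-state channel and $R>0$ with $E_r(R)>0$. For all large $n$ there is a code of length $n$ and rate at least $R$ that can be decoded in time $2^{O(n/\log n)}$ with error probability at most $e^{-nE_r(R)+o(n)}$.

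For each fixed $\theta\in(0,1)$, the same code can be decoded in time $\exp(O(n^\theta\log n))$ with error probability at most $e^{-n\theta E_r(R)+o(n)}$.

**Theorem 2.** On the BSC with rational crossover probability $\beta\in(0,\frac12)$, and for rational $R\in(0,C)$, there are explicit codes of rate at least $R$, decodable in time $2^{O(n/\log n)}$, with error exponent at least

$$\min\Big\{E_r(R),\ \beta\Big(1-\frac RC\Big)\ln\frac1{2\sqrt{\beta(1-\beta)}}\Big\}.$$

Since $E_r(R)=O((C-R)^2)$, these explicit codes have the optimal exponent on an interval of rates ending at $C$.

**Theorem 3.** Fix an alphabet size $q\ge2$ and rationals $\tau\in(0,1-1/q)$ and $R>0$ with $\varepsilon=1-h_q(\tau)-R>0$, where $h_q$ is the $q$-ary entropy function. Fix $\theta$ with $h_q(\tau)/(1-R)<\theta<1$. There are explicit $q$-ary codes with at least $q^{Rn}$ codewords for which all codewords within distance $\tau n$ of any word can be listed in time $\exp(O(n^\theta\log n))$.

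A randomized polynomial-time construction has the same decoding time and, with probability $1-2^{-\Omega(n)}$, list size at most $3/\varepsilon$.

**Theorem 4.** In the setting of Theorem 1, fix $\varepsilon>0$. For infinitely many $n$ there is a code of rate at least $R$ that can be decoded in polynomial time with error probability at most $e^{-n(1/2-\varepsilon)E_r(R)}$.

The first three theorems follow from the next one, and Theorem 4 follows from its analogue on curves. Let $p$ be prime, let $\alpha_1,\dots,\alpha_N\in\mathbb F_p$ be distinct, and let $1\le k\le N$. Write

$$\mathrm{RS}=\{(f(\alpha_1),\dots,f(\alpha_N)):f\in\mathbb F_p[X],\ \deg f<k\}.$$

**Theorem 5.** Let $1\le d\le p$ be an integer. Let $\pi_1,\dots,\pi_N:\mathbb F_p\to[0,1]$ satisfy $\sum_a\pi_i(a)\le1$. At most $p^{O(d)}$ codewords $c\in\mathrm{RS}$ satisfy

$$\prod_{i=1}^N\pi_i(c_i)\ \ge\ e^{3N}d^{-(N-k)}.\tag{1}$$

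If the $\pi_i(a)$ are rationals of bit length $p^{O(1)}$, a list of $p^{O(d)}$ codewords containing all of them can be computed in time $p^{O(d)}$.

In the language of [1], the algorithm carries out roughly $d^{N-k}$ guesses at once. One word in $p^{N-k}$ is a codeword, so $d=p^{1-o(1)}$ reaches the point at which GRAND would meet a wrong codeword. The running time can still be subexponential.

### 1.3 Sources and limitations

The proof builds on the *hidden derivative* method of Brakensiek, Chen, Putterman, Zhang and Zheng [13], who used it to list decode prime-field Reed–Solomon codes up to capacity; see also the exposition [15]. The backward Taylor substitution and the counting of weighted monomials by simplex volumes are theirs. Jeronimo [14, §1.2] obtained an interpolant of order $d$ for input lists of average size about $d^{1-k/N}/\log^4d$, and applied it to bounded lists.

Three ingredients are new.

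1. We choose multiplicities proportional to $\ln(d\pi_i(a))$. This replaces the arithmetic mean of the list sizes by their geometric mean, which is what Shannon's bounds require. Variable multiplicities go back to Koetter and Vardy [16], who take them proportional to $\pi_i(a)$.
2. We solve the resulting differential equation when its degree exceeds the characteristic. This extends Kopparty's algorithm [17] and allows $d$ close to $p$.
3. We carry the method to curves over a fixed field, with a subcode on which root finding takes polynomial time.

We do not attain the full exponent, or list-decoding capacity, in polynomial time. The algorithms are not practical and, unlike GRAND, they apply only to particular codes.

Throughout, $H_m=\sum_{j=1}^m1/j\le1+\ln m$.

## 2. Proof of Theorem 5

Define Hasse derivatives by $f(X+T)=\sum_jf^{[j]}(X)T^j$. For $Q\in\mathbb F_p[X,Y_0,\dots,Y_{d-1}]$ write

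$$Q[f]=Q(X,f,f^{[1]},\dots,f^{[d-1]}).$$

We first find $Q\ne0$ such that $Q[f]=0$ for every $f$ satisfying (1). We then solve this equation.

### 2.1 Interpolation

Put

$$\lambda=8d^2,\qquad M=\lambda d,\qquad \Delta=\lfloor\lambda(kH_d+2N)\rfloor,\qquad v=\frac{M^d}{(d!)^2}.$$

If $d\pi_i(a)\le1$, set $m_{i,a}=0$. Otherwise choose an integer $m_{i,a}$ with

$$\lambda\ln(d\pi_i(a))\le m_{i,a}\le\lambda\ln(d\pi_i(a))+2.$$

The left inequality holds in both cases.

**Unknowns.** Give $Y_j$ weight $j+1$. Call $\mathbf u\in\mathbb Z_{\ge0}^d$ *admissible* if $Y^{\mathbf u}$ has weight at most $M$, and write $|\mathbf u|=\sum_j u_j$. We seek $Q$ in the span of the monomials $X^\ell Y^{\mathbf u}$ with $\mathbf u$ admissible and $\ell+k|\mathbf u|<\Delta$. Then $\deg Q[f]<\Delta$ whenever $\deg f<k$.

The simplex $\Sigma=\{\mathbf t\in\mathbb R_{\ge0}^d:\sum_j(j+1)t_j\le M\}$ has volume $v$. Its centroid has coordinate sum $MH_d/(d+1)\le\lambda H_d$. Rounding a point of $\Sigma$ down gives an admissible vector with no larger coordinate sum. So the number of unknown coefficients is

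$$\sum_{\mathbf u\text{ admissible}}(\Delta-k|\mathbf u|)_+\ \ge\ \int_\Sigma(\Delta-k|\mathbf t|)\,d\mathbf t\ \ge\ v(2\lambda N-1)\ >\ \sqrt e\,v\lambda N.\tag{2}$$

**Constraints.** For each pair $(i,a)$ we require that $T^{m_{i,a}}$ divide

$$Q\Big(\alpha_i+T,\ \ a-\sum_{j=1}^{d-1}(-T)^jY_j+T^dZ,\ \ Y_1,\dots,Y_{d-1}\Big),\tag{3}$$

where $Z$ is a new variable. These are homogeneous linear conditions on $Q$.

To count them, give $T$ weight $-1$ and $Z$ weight $d+1$. Every term substituted for $X$ has weight at most $0$, and every term substituted for $Y_0$ has weight at most $1$. Hence all monomials of (3) have weight at most $M$. The coefficient of $T^\ell$ is therefore a polynomial of weight at most $M+\ell$ in $d$ variables of weights $2,\dots,d+1$.

Let $\omega=2+\dots+(d+1)$, and note that $\omega+2\le\lambda/2$. The unit cubes based at the exponent vectors of such a polynomial lie in the corresponding simplex with weight bound $M+\ell+\omega$. Their number is thus at most

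$$\frac{(M+\ell+\omega)^d}{d!\,(d+1)!}\le\frac v{d+1}\,e^{(\ell+\omega)/\lambda}.$$

Now sum over $0\le\ell<m_{i,a}$. A pair with $m_{i,a}>0$ imposes at most

$$\frac{v\lambda}{d+1}\,e^{(m_{i,a}+\omega)/\lambda}\le\sqrt e\,v\lambda\,\pi_i(a)$$

conditions. There are at most $\sqrt e\,v\lambda N$ conditions in total, so by (2) a nonzero $Q$ exists. The system has at most $\Delta(M+1)^d=p^{O(d)}$ unknowns and can be formed and solved in time $p^{O(d)}$.

**Vanishing.** Suppose $f(\alpha_i)=a$. Expanding $f((\alpha_i+T)-T)$ gives

$$a\equiv\sum_{j=0}^{d-1}(-T)^jf^{[j]}(\alpha_i+T)\pmod{T^d}.\tag{4}$$

So $Q[f](\alpha_i+T)$ is obtained from (3) by substituting polynomials in $T$ for $Z$ and the $Y_j$. It is therefore divisible by $T^{m_{i,a}}$.

If the codeword $c$ of $f$ satisfies (1), the number of zeros of $Q[f]$, counted with multiplicity, is at least

$$\sum_im_{i,c_i}\ge\lambda\sum_i\ln(d\pi_i(c_i))\ge\lambda(k\ln d+3N)\ge\Delta.\tag{5}$$

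Hence $Q[f]=0$.

### 2.2 Solving the equation

**Reduction to a nonsingular equation.** We build a chain of nonzero polynomials starting from $Q$. Given a member $P$ that involves some $Y_j$, define the next member as follows.

* If some $\partial P/\partial Y_j$ is nonzero, take this derivative for the largest such $j$.
* Otherwise all $Y$-exponents of $P$ are divisible by $p$, so $P=\sum_{\ell=0}^{p-1}X^\ell P_\ell^{\,p}$ for some polynomials $P_\ell$. Take any nonzero $P_\ell$.

Each step lowers the total $Y$-degree and preserves the bound $\ell+k|\mathbf u|<\Delta$ on monomials. So the chain ends, after at most $M$ steps, in a nonzero polynomial in $X$ alone.

A step of the second kind loses no solutions. Indeed $P_\ell[f]^p\in\mathbb F_p[X^p]$, and $1,X,\dots,X^{p-1}$ are linearly independent over that ring. Thus $P[f]=0$ forces every $P_\ell[f]=0$.

Each solution $f$ of $Q[f]=0$ is therefore lost at a step of the first kind. That is, some member $P$ of the chain satisfies

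$$P[f]=0,\qquad S[f]\ne0,\qquad\text{where } S=\partial P/\partial Y_j,\tag{6}$$

and $P$ involves each $Y_i$ with $i>j$ only through $Y_i^p$.

**Lifting.** Take an extension $\mathbb K$ of $\mathbb F_p$ with $\Delta\le|\mathbb K|\le p\Delta$. Since $\deg S[f]<\Delta$, there is $\alpha\in\mathbb K$ with $S[f](\alpha)\ne0$. Write $T=X-\alpha$ and $f=\sum_r\gamma_rT^r$. We claim that $P$, $\alpha$ and $\gamma_0,\dots,\gamma_{d-1}$ determine $f$.

Let $d\le r<k$, and suppose $g=\sum_{\ell<r}\gamma_\ell T^\ell$ is known. Modulo $T^{r-j+1}$ we have:

* $f^{[i]}\equiv g^{[i]}$ for $i<j$;
* $f^{[j]}\equiv g^{[j]}+\binom rj\gamma_rT^{r-j}$;
* $(f^{[i]})^p\equiv(g^{[i]})^p$ for $j<i<d$, because $T$ divides $f^{[i]}-g^{[i]}$ and $r-j+1\le p$.

As $r-j\ge1$, Taylor expansion in $Y_j$ gives

$$0=P[f]\equiv P[g]+S(\alpha,\gamma_0,\dots,\gamma_{d-1})\binom rj\gamma_rT^{r-j}\pmod{T^{r-j+1}}.$$

The value of $S$ here is $S[f](\alpha)\neq0$, and $\binom rj\ne0$ because $r<p$. This determines $\gamma_r$ and proves the claim.

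The algorithm tries all choices of $(P,\alpha,\gamma_0,\dots,\gamma_{d-1})$, of which there are at most $M|\mathbb K|^{d+1}=p^{O(d)}$. It runs the recursion whenever the value of $S$ is nonzero, and keeps the results that lie in $\mathbb F_p[X]$ and have degree below $k$. This proves Theorem 5. ∎

### 2.3 Boxes and sharpness

A *box* is a product set $\mathcal B=S_1\times\dots\times S_N\subseteq\mathbb F_p^N$.

**Corollary 6.** Every box satisfies

$$|\mathrm{RS}\cap\mathcal B|\le p^{O(d)}\big(1+(e^3p/d)^N\,p^{k-N}|\mathcal B|\big).$$

*Proof.* Let $\Gamma_0=\max\{1,e^{-3N}d^{N-k}\}$. A box of size at most $\Gamma_0$ contains $p^{O(d)}$ codewords, by Theorem 5 with $\pi_i$ uniform on $S_i$. Split a larger box by fixing coordinates one at a time, stopping when the pieces first have size at most $\Gamma_0$. The pieces then have size more than $\Gamma_0/p$, so there are at most $p|\mathcal B|/\Gamma_0$ of them. ∎

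The next proposition is not needed later. It shows that the bound $p^{O(d)}$ is optimal when $d$ is a fixed power $p^\theta$ with $0<\theta<1$.

**Proposition 7.** Let $N=p$, $k=(p+1)/2$, $10^5\le d\le p$ and $t=\lfloor d/10^5\rfloor$. For suitable $\pi_i$, at least $\binom pt$ codewords satisfy (1).

*Proof.* For each $t$-element set $I\subset\mathbb F_p$ let $f_I=\sum_{s\in I}(X-s)^{(p-1)/2}$. Its coefficients give the first $t$ power sums of $I$, so the $f_I$ are distinct by Newton's identities.

The value $f_I(x)$ is the reduction of the integer $u_x=\sum_{s\in I}\chi(x-s)$, where $\chi$ is the Legendre symbol. Since $\sum_x\chi(x-s)\chi(x-s')=-1$ for $s\ne s'$, we have $\sum_xu_x^2\le tp$. Hence $\sum_x|u_x|\le p\sqrt t$.

Take $\pi_i(u)=e^{-|u|/\sqrt t}/(3\sqrt t)$ for $|u|<p/2$. These weights sum to at most $1$. Their product along $f_I$ is at least $(3e\sqrt t)^{-p}\ge e^{3p}d^{-(p-1)/2}$. ∎

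## 3. List-decoding capacity: proof of Theorem 3

Let $b=\lceil\log_q(2n)\rceil$ and choose a prime $p\in(q^b/2,q^b]$. Then $n<p=O(n)$. Put

$$N=\lfloor n/b\rfloor,\qquad k=\lceil Rn\ln q/\ln p\rceil,\qquad d=\lceil n^\theta\rceil.$$

To encode, write each symbol of a Reed–Solomon codeword as $b$ digits in base $q$, and pad with zeros to length $n$.

Given a received word, let $u_i(a)$ be the distance from its $i$th block to the digit string of $a$. Set

$$\pi_i(a)=\Big(\frac\tau{q-1}\Big)^{u_i(a)}(1-\tau)^{b-u_i(a)}.$$

These are probabilities of distinct strings under $q$-ary symmetric noise, so $\sum_a\pi_i(a)\le1$. Every codeword within distance $\tau n$ has $\prod_i\pi_i(c_i)\ge q^{-nh_q(\tau)}$. On the other hand,

$$e^{3N}d^{-(N-k)}=q^{-n\theta(1-R)+o(n)}.$$

Since $\theta(1-R)>h_q(\tau)$, condition (1) holds for large $n$. Theorem 5 gives the first assertion.

For the second we pass to a pseudorandom subcode, as in [22]. Build the code above at rate $R+\varepsilon/2$, with dimension $k'$. Let $L=\lceil3/\varepsilon\rceil$. Draw $F:\mathbb F_p^k\to\mathbb F_p^{k'-k}$ from an $L$-wise independent family, for instance a projection of a random polynomial of degree less than $L$ over $\mathbb F_{p^{k'}}$. Encode $u$ using the coefficient vector $(u,F(u))$.

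By the first assertion, each ball of radius $\tau n$ holds $q^{o(n)}$ words of the larger code. Any $L$ of them all lie in the subcode with probability at most $p^{-(k'-k)L}\le q^{-3n/2+o(n)}$. A union bound over the $q^n$ balls shows that, with probability $1-q^{-n/2+o(n)}$, every list has size at most $L-1\le3/\varepsilon$.

Decoding the larger code and discarding non-members takes the time given by the first assertion at rate $R+\varepsilon/2$. Thus, for the randomized construction, the time bound in Theorem 3 is to be read with $h_q(\tau)/(1-R-\varepsilon/2)<\theta<1$. ∎

## 4. The random-coding exponent: proof of Theorem 1

Choose $\rho\in(0,1]$ attaining $E_r(R)$, and put $r=E_0(\rho)/\rho$. Then $r>R$ and

$$E_r(R)=\rho(r-R).$$

### 4.1 Decoding by guessing ranks

Let $\mathcal C\subseteq\mathbb F_q^N$ be an outer code in which any $k$ coordinates determine the codeword. Let $\mu$ attain the maximum defining $E_{0,b}(\rho)$. Draw input blocks $\phi_i(a)$ independently from $\mu$, for all $i\le N$ and $a\in\mathbb F_q$. Transmit $c\in\mathcal C$ as $\phi_1(c_1)\cdots\phi_N(c_N)$.

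Let $V(y\mid x)=\max_\sigma W_b(y\mid x,\sigma)$. Given output blocks $y_1,\dots,y_N$, define the *guessing ranks*

$$G_i(a)=\#\{a':V(y_i\mid\phi_i(a'))\ge V(y_i\mid\phi_i(a))\},\qquad G(w)=\prod_iG_i(w_i).$$

We will have $b=O(\log n)$, so the order of the values of $V$ can be stored in the description of the code. The $j$th smallest value of $G_i$ is at least $j$. Therefore

$$\sum_a1/G_i(a)\le H_q.\tag{7}$$

**Lemma 8.** Let $0<\Gamma\le q^{N-k}(2H_q)^{-N}$. Suppose a decoder finds a list of codewords containing all $w\in\mathcal C$ with $G(w)\le\Gamma$, and outputs a member with least $G$. For each message and initial state, its error probability, averaged over the $\phi_i$, is at most

$$\Gamma^{-\rho}\big(A+A^2q^\rho e^{-bE_{0,b}(\rho)}\big)^N.$$

*Proof.* Let $c$ be sent. An error requires either $G(c)>\Gamma$, or $G(w)\le G(c)$ for another codeword $w$.

Condition on the value of $G(c)$. In each coordinate the labels $a\ne c_i$ are exchangeable. So the probability that $G(w)\le G(c)$ depends only on the set $J=\{i:w_i\ne c_i\}$. Among the $(q-1)^{|J|}$ words with a given nonempty $J$, at most $q^{k-N+|J|}$ are codewords. This is a fraction at most $2^Nq^{k-N}$.

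By (7), at most $G(c)H_q^N$ words of $\mathbb F_q^N$ satisfy $G(w)\le G(c)$. The conditional expected number of competing codewords is thus at most $G(c)/\Gamma$. Consequently the error probability is at most

$$\mathbb E\min\{1,G(c)/\Gamma\}\le\Gamma^{-\rho}\,\mathbb E\,G(c)^\rho.$$

It remains to bound this guessing moment, which we do as in [2, 18]. Summing over intermediate states shows that the probability of the output is at most $\prod_iV(y_i\mid\phi_i(c_i))$. By independence of the $\phi_i$,

$$\mathbb E\,G(c)^\rho\le\prod_i\mathbb E_{\phi_i}\sum_{y_i}V(y_i\mid\phi_i(c_i))\,G_i(c_i)^\rho.\tag{8}$$

Put $s=1/(1+\rho)$, and fix $\phi_i(c_i)=x$ and $y_i=y$ with $V(y\mid x)>0$. Using $(1+u)^\rho\le1+u^\rho$, then Jensen's and Markov's inequalities, we get

$$\mathbb E\,G_i(c_i)^\rho\le1+\Big(q\sum_{x'}\mu(x')\frac{V(y\mid x')^s}{V(y\mid x)^s}\Big)^\rho.$$

Multiply by $\mu(x)V(y\mid x)$ and sum over $x,y$. Since $1-s\rho=s$ and $\sum_yV(y\mid x)\le A$, each factor of (8) is at most

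$$A+q^\rho\sum_y\Big(\sum_x\mu(x)V(y\mid x)^s\Big)^{1+\rho}.$$

Finally, $V^s\le\sum_\sigma W_b(\cdot\mid\cdot,\sigma)^s$. By convexity of $u^{1+\rho}$, the sum over $y$ is at most $A^{1+\rho}e^{-bE_{0,b}(\rho)}$. ∎

### 4.2 Parameters

Choose a prime $q=p\in(n,2n]$ and set

$$b=\lceil(\ln p)/r\rceil,\qquad N=\lfloor n/b\rfloor,\qquad k=\lceil Rn/\ln p\rceil.$$

Take $\mathcal C=\mathrm{RS}$ and pad the transmission to length $n$. The rate is at least $R$, and the inner tables have $O(n^2)$ entries. Moreover,

$$N=O(n/\log n),\qquad (N-k)\ln p=(r-R)n-o(n).$$

By (7) we may apply Theorem 5 with $\pi_i=1/(H_pG_i)$. It provides the decoder of Lemma 8, running in time $p^{O(d)}$, with

$$\Gamma=d^{N-k}(e^3H_p)^{-N}.\tag{9}$$

Suppose $\ln d/\ln p\to\theta\in(0,1]$. Then $\ln\Gamma=\theta(r-R)n-o(n)$. Also $p^\rho\le e^{bE_0(\rho)}$, so the expression in parentheses in Lemma 8 is $e^{o(b)}$. The expected error probability is therefore at most

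$$e^{-n\theta\rho(r-R)+o(n)}=e^{-n\theta E_r(R)+o(n)}.$$

Apply Markov's inequality and a union bound over initial states and over $d\le p$. With probability $1-o(1)$, one choice of inner tables meets all the bounds of Lemma 8 to within a factor $n^2$. The choices $d=\lceil n/\ln^2n\rceil$ and $d=\lceil n^\theta\rceil$ give the two assertions. ∎

## 5. Explicit codes for the BSC: proof of Theorem 2

Corollary 6 will replace the randomness used in Lemma 8. Choose $\rho$ and $p$ as in Section 4, and take

$$\frac{\ln p}C-2\le b\le\frac{\ln p}C,\qquad N=\lfloor n/b\rfloor,\qquad k=\lceil Rn/\ln p\rceil,\qquad d=\lceil n/\ln^2n\rceil.$$

Then $k/N\to R/C$. Put $\xi=p^\rho e^{-bE_0(\rho)}$. Since $E_0(\rho)\le\rho C$, we have $\xi\ge1$. Also

$$p^{-\rho(N-k)}\xi^N=e^{-nE_r(R)+o(n)}.\tag{10}$$

**The inner code.** Identify $\{0,1\}^b$ with $\mathbb F_{2^b}$, and fix a subspace of dimension $\lceil\log_2p\rceil$. A given nonzero word lies in a random nonzero multiple of this subspace with probability at most $2p2^{-b}$. By Markov's inequality, some multiple has at most $\kappa\binom bu$ words of each weight $u\ge1$, where $\kappa=4bp2^{-b}$.

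There are only $n^{O(1)}$ multiples, so one can be found by search. Let $\phi$ inject $\mathbb F_p$ into it, and use $\phi$ in every coordinate.

A nonzero weight $u$ can occur only if $\binom bu\ge1/\kappa=e^{b(\ln2-C)-o(b)}$. This forces $u\ge(\beta-o(1))b$. The concatenated code thus has minimum distance at least

$$(\beta(1-R/C)-o(1))\,n.\tag{11}$$

**The decoder.** Compute the list for the threshold (9), which is now $\Gamma=p^{N-k}e^{-o(n)}$. Output the member nearest to the received word.

**A moment bound.** Fix the transmitted $c$. Call $w\in\mathbb F_p^N$ a *competitor* if its binary image is at least as near to the received word as that of $c$. For nonempty $J\subseteq\{1,\dots,N\}$, let $U_J$ count the competitors that differ from $c$ exactly on $J$. Let $m=b|J|$, and let $t$ be the noise weight on these $m$ bits.

Given $t$, the probability that a difference pattern $u\in\{0,1\}^m$ yields a word at least as near depends only on the weight of $u$. These probabilities sum to $\binom m{\le t}$. Among patterns with any prescribed block weights, at most a fraction $\kappa^{|J|}$ arise from words differing from $c$ exactly on $J$. Hence

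$$\mathbb E[U_J\mid t]\le(4bp)^{|J|}\,2^{-m}\binom m{\le t}.$$

The quantity $2^{-m}\binom m{\le t}$ is the probability that a uniform word is at least as likely as the transmitted one. Its $\rho$th moment is at most $e^{-mE_0(\rho)}$, by the calculation in Lemma 8. Therefore

$$\mathbb E\big[\mathbb E[U_J\mid t]^\rho\big]\le(4b\xi)^{|J|}.\tag{12}$$

**Missing the transmitted word.** We have $G_i(c_i)=1+U_{\{i\}}$, and these variables are independent. By (12) and Jensen's inequality,

$$\Pr[G(c)>\Gamma]\le\Gamma^{-\rho}(1+4b\xi)^N.$$

By (10), this is at most $e^{-nE_r(R)+o(n)}$.

**Competing codewords.** Fix $J$. Partition the words differing from $c$ exactly on $J$ according to their vector of blockwise distances from $c$. This gives at most $(b+1)^N=e^{o(n)}$ boxes.

Given $t$, all words in a box $\mathcal B$ have the same probability $\psi_{\mathcal B}(t)$ of being competitors. By Corollary 6, the box holds at most $e^{o(n)}(1+p^{k-N}|\mathcal B|)$ codewords. So, given $t$, the probability of a competing codeword with this $J$ is at most

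$$e^{o(n)}\sum_{\mathcal B:\ \mathcal B\cap\mathrm{RS}\ne\emptyset}\psi_{\mathcal B}(t)\ +\ \min\big\{1,\ e^{o(n)}p^{k-N}\,\mathbb E[U_J\mid t]\big\}.$$

For a box at binary distance $D$ from $c$, the Bhattacharyya bound gives $\mathbb E\,\psi_{\mathcal B}\le(2\sqrt{\beta(1-\beta)})^D$. In the first term every box contains a codeword, so $D$ is at least the quantity (11).

For the second term use $\min\{1,u\}\le u^\rho$. By (12), (10) and $\xi\ge1$, its expectation is at most $e^{-nE_r(R)+o(n)}$. Summing over the $2^N=e^{o(n)}$ sets $J$ completes the proof. ∎

## 6. Polynomial time: proof of Theorem 4

To keep $d$ constant we use long codes over a fixed field. We use standard facts about function fields [24]. Let $p$ be a large fixed prime, $q=p^2$ and $d=\lfloor p/\ln p\rfloor$. In this section "bounded" means bounded in terms of $p$.

For each $m\ge2$, the Garcia–Stichtenoth tower [19] gives a function field $K/\mathbb F_q$ with these properties:

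* its genus satisfies $g<p^m$;
* it is separable of degree $p^{m-1}$ over $\mathbb F_q(x)$;
* the pole of $x$ is totally ramified, with a single place $P_\infty$ above it;
* $p^2-p$ finite rational places split completely, giving rational places $P_1,\dots,P_N$ with $N=p^m(p-1)$.

**Proposition 9.** Let $k/N$ tend to a constant in $(0,1)$ as $m\to\infty$. For large $m$, the code $\{(f(P_i))_i:f\in L(kP_\infty)\}$ has an $\mathbb F_p$-linear subcode $\mathcal C$ of size at least $q^{k-g-d(k/p+1)}$ with the following property. Given weights $\pi_i$ on $\mathbb F_q$ as in Theorem 5, one can compute in polynomial time a list containing every $c\in\mathcal C$ with

$$\prod_i\pi_i(c_i)\ge e^{5N}d^{-(N-k)}.\tag{13}$$

*Proof.* **Step 1: interpolation.** For $j<p$ put $f^{[j]}=(d/dx)^jf/j!$. Let $D$ be twice the different of $K/\mathbb F_q(x)$. The Hurwitz formula gives $\deg D\le8p^m$, so $d\deg D\le N$ for large $p$.

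The zero divisor of $dx$ is at most $D/2$, and $P_\infty$ lies in the support of $D$. Thus $f\in L(kP_\infty)$ implies $f^{[j]}\in L(kP_\infty+jD)$.

Keep the parameters of §2.1. Take $Q=\sum a_{\mathbf u}Y^{\mathbf u}$, summed over admissible $\mathbf u$, with

$$a_{\mathbf u}\in L\big((\Delta+g-1-k|\mathbf u|)P_\infty\big).$$

By Riemann's inequality, (2) is still a lower bound for the number of unknowns.

At $P_i$, expand the coefficients in the local parameter $T=x-x(P_i)$ and impose the conditions (3). Powers of $T$ only lower weights, so the bound on the number of conditions is unchanged. Hence a nonzero $Q$ exists. Identity (4) holds for power series, since it holds for each power of $T$.

If $f$ satisfies (13), the calculation (5) gives at least $\Delta+2\lambda N$ zeros of $Q[f]$. The pole degree of $Q[f]$ is less than $\Delta+g+M\deg D\le\Delta+2\lambda N$. So $Q[f]=0$.

**Step 2: relations among derivatives.** Since $K=\bigoplus_{\ell<p}x^\ell K^p$, the chain of §2.2 can be built over $K$. Every solution satisfies (6) for one of at most $M$ polynomials $P$. Fix one of them.

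Differentiate $P[f]=0$. The variables $Y_i$ with $i>j$ occur only as $p$th powers and contribute nothing. The coefficient of $f^{[j+1]}$ is $(j+1)S[f]\ne0$, so we can solve for $f^{[j+1]}$. Differentiating repeatedly and substituting this expression gives

$$f^{[i]}=\Phi_i(f,\dots,f^{[d-1]})\qquad(0\le i<p).$$

Here the $\Phi_i\in K[Y_0,\dots,Y_{d-1}][1/S]$ do not depend on $f$. Over a common denominator, their numerators and denominator have degree at most some bounded $B$.

Fix a power $h$ of $p$ with $h^{d+1}>((d+1)hB+1)^d$. It depends only on $p$. Clearing denominators and counting coefficients shows that any $d+1$ of the $\Phi_i$ satisfy a nonzero polynomial relation over $K$ with individual degrees below $h$. So for each $J\subseteq\{0,\dots,p-1\}$ of size $d+1$ we obtain such a polynomial $R_J$ with

$$R_J\big((f^{[i]})_{i\in J}\big)=0\quad\text{for all $f$ satisfying (6).}$$

**Step 3: the subcode.** This step combines reduction at a place of large degree, as in Parvaresh–Vardy [21], with an additive version of the evasive varieties of Dvir, Kollár and Lovett [20].

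By the Hasse–Weil bound, for large $m$ there is a place $\mathfrak p$ of degree $\lfloor k/p\rfloor+1$ outside the support of $D$. Let $\mathbb L$ be its residue field, and put $z_i=f^{[i]}(\mathfrak p)\in\mathbb L$.

The map $f\mapsto(z_0,\dots,z_{p-1})$ is injective on $L(kP_\infty)$. Indeed, if all $z_i$ vanish, then $f$ vanishes to order at least $p$ at $\mathfrak p$, and $p\deg\mathfrak p>k$.

Define $\mathcal C$ by the equations

$$\sum_{i=0}^{p-1}i^\ell\,z_i^{\,h^i}=0\qquad(0\le\ell<d),\tag{14}$$

with $0^0=1$. They are $\mathbb F_p$-linear in $f$ and independent of the decoder's input. They reduce the size by a factor at most $|\mathbb L|^d$, which gives the stated bound.

**Step 4: finiteness.** Scale each $R_J$ so that its coefficients have minimum valuation zero at $\mathfrak p$. Let $\bar R_J\ne0$ be its reduction. We claim that (14) and the equations $\bar R_J=0$ have only finitely many common solutions over $\overline{\mathbb L}$.

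Otherwise the solution set contains an irreducible curve. Choose a valuation $\nu$ of its function field at a pole of some coordinate. Then $\gamma=\min_ih^i\nu(z_i)$ is negative.

Divide (14) by a power $z_i^{h^i}$ of minimum valuation and take residues. This gives a linear dependence among those columns of the Vandermonde matrix $(i^\ell)$ at which the minimum is attained. Any $d$ columns are independent, so the minimum is attained on some set $J$ of $d+1$ indices.

The monomial $\prod_{i\in J}z_i^{u_i}$ has valuation $\gamma\sum_{i\in J}u_ih^{-i}$. For $0\le u_i<h$ these valuations are all distinct. So $\bar R_J$ cannot vanish on the curve, a contradiction.

**Step 5: the algorithm.** For each $P$ we have a zero-dimensional system over $\mathbb L$ with boundedly many variables and equations, all of bounded degree. Elimination takes boundedly many field operations. Univariate roots can be found by Berlekamp's algorithm in deterministic polynomial time, because $p$ is fixed. From each solution we recover $f$, if it exists, by linear algebra.

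Interpolation is a linear system of size $O(N)$. The other computations in $K$ involve boundedly many functions, each of pole degree $O(N)$. Each is a quotient of elements of $L(uP_\infty)$ for some $u=O(N)$. We include in the description of the code bases of these spaces [23], with their expansions to precision $O(N)$ at the $P_i$ and at $\mathfrak p$. Arithmetic, differentiation, $p$th roots and reduction at $\mathfrak p$ then become linear algebra of polynomial size. ∎

**Proof of Theorem 4.** Take $\rho$ and $r$ as in Section 4, and fix a small $\eta>0$. Use Proposition 9 with $k=\lceil(R/r+\eta)N\rceil$. Take random inner codes of length $b=\lceil(\ln q)/r\rceil$, so that $n=bN$.

As $p\to\infty$, the fraction $(g+d(k/p+1))/N$ tends to $0$. The rate therefore exceeds $R$ for large $p$.

Any $k+1$ coordinates determine an outer codeword. So Lemma 8 applies with $k+1$ in place of $k$ and with $\Gamma=d^{N-k}(e^5H_q)^{-N}$. Since $\ln d/\ln q\to\frac12$, the resulting exponent tends, as $p\to\infty$, to

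$$\tfrac12\,\rho r\,(1-R/r-\eta)=\tfrac12\big(E_r(R)-\eta\rho r\big).$$

Choose $\eta$ small, then fix $p$ large, and let $m\to\infty$. Markov's inequality supplies inner tables that work for all initial states. ∎

The factor $\frac12$ has a specific source. Step 1 needs $d$ to be at most about $N/g$, and the Drinfeld–Vlăduţ bound limits $N/g$ asymptotically to $\sqrt q-1$. Whether the full exponent can be attained in polynomial time remains open.
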